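\documentclass[oneside]{amsart}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\rk}{\operatorname{rk}}

\title[Bloch--Kato vanishing in every depth]{Bloch--Kato vanishing in every depth for a Zariski dense set of hyperelliptic curves}
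\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geq 2$ we construct a number field $K$ and a set of genus $g$ curves over $K$, Zariski dense in the hyperelliptic locus, that satisfy the $2$-adic Bloch--Kato vanishing conjecture of the Chabauty--Kim method in all depths simultaneously. The curves have good ordinary reduction above $2$ and open Galois image in $\GSp_{2g}(\Z_2)$. For each of them, we determine the dimension of the Selmer group of every graded piece of the fundamental group of depth at least $2$, over every layer of the $2$-division tower.
\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $K$, a smooth projective curve $X/K$ of genus $g\geq 2$ with a rational base point and Jacobian $J$, and a prime $p$ above which $X$ has good reduction. Write $U[1],U[2],\dots$ for the graded pieces of the $\Q_p$-pro-unipotent fundamental group of $X$. The \textit{Chabauty--Kim method} \cite{Kim05,Kim09,DogNF} compares a global with a local Selmer variety. It produces equations for $X(K)$ in depth $n$ as soon as
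\begin{equation}\label{KimIneq}
\rk J(K)+\sum_{k=2}^n\dim H^1_f(K,U[k])<\sum_{k=1}^n\sum_{v\mid p}\dim H^1_f(K_v,U[k]).
\end{equation}
The local terms can be read off from Hodge numbers. The global terms are governed, through duality, by the following case of the conjectures of Bloch and Kato \cite{BK,FPR}.

\begin{conjecture}\label{BKconj}
For every $n\geq 2$ one has $H^1_f(K,U[n]^*(1))=0$.
\end{conjecture}

This is the hypothesis behind the predicted range of the method at a given depth; see \cite[\S2.1]{Ber}. For Tate motives the corresponding statement is a theorem of Soul\'e \cite{Sou}. Automorphic methods treat adjoint representations in regular weight \cite{NT}, but the Hodge--Tate weights of $U[n]$ are far from regular.

For curves there are two kinds of unconditional results. The first kind is asymptotic. Following Coates--Kim \cite{CK}, Zehavi \cite{Zeh} has proved over $\Q$, for odd $p$, that $\dim H^2(G_{\Q,S},U[n])=o(\dim U[n])$. This gives Kim's dimension inequality for large $n$, but it gives Conjecture \ref{BKconj} for no value of $n$. The second kind is explicit. The $2$-descents of Dogra \cite{Dog} in depth $2$, and of Berry \cite{Ber} in depth $3$, bound the Selmer groups of an individual hyperelliptic curve in terms of class groups. Each depth calls for a new computation, and Berry shows that the depth $3$ bound cannot be expected to reach the conjectural value.

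We prove Conjecture \ref{BKconj} in full, at $p=2$, for a Zariski dense set of hyperelliptic curves of each genus. Put $u_n=\dim U[n]$ and $\ell_n=\frac1n\sum_{k\mid n}\mu(k)g^{n/k}$.

\begin{introtheorem}[Theorems \ref{vanishing} and \ref{existence}]\label{ThmA}
Let $g\geq 2$. There are a number field $K$ and a set of points $a\in K^{2g+1}$ with distinct coordinates, Zariski dense in $\mathbb{A}^{2g+1}$, for which the curve
\[
X:\ y^2=(x-a_1)\cdots(x-a_{2g+1})
\]
has the following properties at $p=2$. Here $L$ is any finite extension of $K$ inside $K(J[2^\infty])$.
\begin{itemize}
\item[(1)] The curve has good ordinary reduction above $2$, and the image of $G_K$ in $\GSp_{2g}(\Z_2)$ is open.
\item[(2)] For every $n\geq 2$,
\[
H^1_f(L,U[n]^*(1))=0\qquad\text{and}\qquad \dim H^1_f(L,U[n])=[L:\Q]\Big(\frac{u_n}{2}-\ell_n\Big).
\]
\item[(3)] Let $W$ be an algebraic representation of $\GSp_{2g}$ over $\Q_2$, and let $S$ be a finite set of places of $L$ containing those above $2$ and $\infty$ and those of bad reduction. Then $H^j(G_{L,S},W)\to\bigoplus_{v\in S}H^j(L_v,W)$ is injective for $j=1,2$.
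\end{itemize}
\end{introtheorem}

By (1), these Jacobians have geometric endomorphism ring $\Z$. For $n=3$, the dimension in (2) is $[L:\Q]\,g(g^2-1)$, in agreement with the conditional computation in \cite[\S2.1]{Ber}. Part (3) is the local--global form of Jannsen's conjecture \cite{Jan} for all powers of $X$ and all Tate twists. As a consequence, we can evaluate the gap in \eqref{KimIneq} exactly.

\begin{introtheorem}[Proposition \ref{gap}]\label{ThmB}
Let $X$ and $L$ be as in Theorem \ref{ThmA}, and put $d=[L:\Q]$. Then $\rk J(L)\leq gd$. Over $L$, the right-hand side of \eqref{KimIneq} exceeds the left-hand side by
\[
gd-\rk J(L)+\frac d2\sum_{k=2}^n u_k.
\]
In particular, \eqref{KimIneq} holds for every $n\geq 2$ and every $L$.
\end{introtheorem}

These results fall short of Conjecture \ref{BKconj} for an arbitrary curve. The field $K$ depends on $g$ and has large degree, and the points $a$ that we construct have natural density zero. We also make no claim about finiteness of Chabauty--Kim sets, which over a number field requires more than \eqref{KimIneq} \cite{DogNF}.

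The proof replaces one descent for each depth by a single descent over $K(J[2^\infty])$. The field $K$ has four places above $2$, and ordinary reduction gives a Lagrangian subspace of $J[2]$ at each. We place these subspaces so that the four resulting local conditions are linearly independent modulo $2$ in every depth. A non-zero Selmer class then produces a quadratic extension of $K(J[2^\infty])$ that is ramified above at most one of the four places (Section \ref{DescentSection}). Sections \ref{MonodromySection}--\ref{CurveSection} construct curves for which there is no such extension.

Two deep theorems are used. One is that of Brendle--Margalit--Putman \cite{BMP} on the hyperelliptic Torelli group. The other is Kai's number field version \cite{Kai} of the Green--Tao--Ziegler theorem. Several ideas are also borrowed. Prime values of linear forms were combined with descent in \cite{HSW,KP}. Our towers of fields adapt the primitive ramification of \cite{GJ,MN}, and are in the spirit of \cite{Oza}. We control a kernel through injectivity on $H^2$, as in \cite{Sta}, and detect Brauer classes by specialisation, as in \cite{Har}.

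\subsection{Notation and conventions}

From now on $p=2$ and $m=2g+1$. Indices of the coordinates $a_j$ are read modulo $m$. The cyclotomic character has Hodge--Tate weight $1$. At an odd place, $H^1_f$ is the unramified subspace.

We write $T=T_2J$, $V=T\otimes\Q_2$ and $K_\infty=K(J[2^\infty])$. With $\nu$ the similitude character, we put
\[
G=\{\gamma\in\GSp_{2g}(\Z_2):\ \gamma\equiv 1\ (\mathrm{mod}\ 2),\ \nu(\gamma)\equiv 1\ (\mathrm{mod}\ 4)\}.
\]
For a free module $M$ we denote by $\Lie_n(M)$ the degree $n$ part of the free Lie algebra on $M$. It is a free module, and its formation commutes with base change.

Groups of square classes $L^\times\otimes\F_2$ are treated as $\F_2$-vector spaces, and $\chi_u$ is the quadratic character attached to $u$. We put $B=\langle i,1+i\rangle\subset\Q(i)^\times\otimes\F_2$. For a $2$-adic field, $\delta$ is the square class of the unramified quadratic extension.

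\section{Descent over the $2$-division tower}\label{DescentSection}

Let $X$ be the curve $y^2=\prod_j(x-a_j)$ over $K$. The graded Lie algebra $\bigoplus_n U[n]$ is the free Lie algebra on $V$ modulo the ideal generated by the symplectic class $\omega\in\wedge^2V$ \cite{Lab}. In particular, $U[n]$ is an algebraic representation of $\GSp_{2g}$ and a quotient of $\Lie_n(V)$.

The group $J[2]$ is generated by the classes $e_j=(a_j,0)-\infty$, subject to the single relation $\sum_je_j=0$. For $\alpha\in\{0,1,2,3\}$ define the $g$-dimensional subspace
\[
\Lambda_\alpha=\langle e_{\alpha+j}+e_{\alpha-j}:\ 1\leq j\leq g\rangle\subset J[2].
\]
It contains $e_\alpha$, which is the sum of the displayed generators.

\begin{lemma}\label{four}
For every $n\geq2$, the map $\Lie_n(J[2])\to\bigoplus_{\alpha=0}^3\Lie_n(J[2]/\Lambda_\alpha)$ is surjective.
\end{lemma}

\begin{proof}
We extend scalars to $\overline{\F}_2$. The vectors $f_\zeta=\sum_j\zeta^je_j$, for $\zeta^m=1$ and $\zeta\neq1$, form a basis. Modulo $\Lambda_\alpha$ we have
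\[
\zeta^{-\alpha}f_\zeta\equiv\sum_{j=1}^g(\zeta^j+\zeta^{-j})e_{\alpha+j}\equiv\zeta^{\alpha}f_{\zeta^{-1}}.
\]
Choose representatives $\zeta_1,\dots,\zeta_g$ of the pairs $\{\zeta,\zeta^{-1}\}$, and put $x_k=f_{\zeta_k^{-1}}$, $y_k=f_{\zeta_k}$ and $\eta_k=\zeta_k^2$. Then $y_k\equiv\eta_k^\alpha x_k$ modulo $\Lambda_\alpha$, so the $x_k$ give a basis of each of the four quotients.

For $n\geq2$, the space $\Lie_n(J[2]/\Lambda_\alpha)$ is spanned by Lie monomials that involve two different letters $x_k$ and $x_l$. Let $w$ be such a monomial, and mark one occurrence of each of these letters. Replace neither, one or both of the marked letters by the corresponding $y$. This gives four elements of $\Lie_n(J[2])$, whose images are
\[
(w,\theta w,\theta^2w,\theta^3w),\qquad\theta\in\{1,\eta_k,\eta_l,\eta_k\eta_l\}.
\]
As $m$ is odd, we have $\eta_k,\eta_l\neq1$ and $\eta_k\neq\eta_l^{\pm1}$. The four values of $\theta$ are therefore distinct, and the Vandermonde determinant gives the result.
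\end{proof}

\begin{definition}
The curve $X/K$ is \textit{admissible} if $K$ contains $i$, has exactly four places $v_0,\dots,v_3$ above $2$, and the following hold.
\begin{itemize}
\item[(A1)] The image of $G_K$ acting on $T$ is $G$.
\item[(A2)] At $v_\alpha$ the curve has good ordinary reduction, and the kernel of reduction on $J[2]$ is $\Lambda_\alpha$.
\item[(A3)] For each $\alpha$, no quadratic extension of $K_\infty$ is unramified outside the places above $v_\alpha$.
\end{itemize}
\end{definition}

\begin{theorem}\label{vanishing}
An admissible curve has properties \textup{(1)--(3)} of Theorem \ref{ThmA}.
\end{theorem}

\begin{proof}
Property (1) is immediate. Let $W$ be an algebraic representation of $\GSp_{2g}$ without invariants. The group $\mathrm{Gal}(K_\infty/L)$ is open in $G$. Hence $H^1(K_\infty/L,W)$ embeds in $H^1(\mathfrak{gsp}_{2g},W)$ \cite{Laz}, which vanishes because $W$ is semisimple and has no invariants. So restriction gives an injection
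\begin{equation}\label{restriction}
H^1(L,W)\hookrightarrow\Hom(G_{K_\infty},W).
\end{equation}
This applies to $W=U[n]^*(1)$ for $n\geq 2$. Indeed, the centre acts non-trivially if $n\geq3$, and $W$ is irreducible of dimension greater than $1$ if $n=2$.

Put $M=\Hom(\Lie_n(T),\Z_2(1))$, so that $W\subseteq M\otimes\Q_2$. Let $c\in H^1_f(L,W)$, and let $\gamma:G_{K_\infty}\to M\otimes\Q_2$ be its restriction. Then $\gamma$ kills the inertia groups of $K_\infty$ at all odd places.

Let $w$ be a place of $\overline K$ above $v_\alpha$, and let $T_w^+\subset T$ be the Tate module of the connected part of $J[2^\infty]$ at $w$. Consider the saturated sublattice
\[
M_w^+=\Hom(\Lie_n(T/T_w^+),\Z_2(1))\subset M.
\]
By (A2), its image in $M/2M$ is $\overline M_\alpha=\Lie_n(J[2]/\Lambda_\alpha)^*$, which depends only on $\alpha$.

The kernel of $\Lie_n(T)\to\Lie_n(T/T^+_w)$ has Hodge--Tate weights at least $1$. So the crystalline representation $W'=(M/M_w^+)\otimes\Q_2$ has weights at most $0$. By \cite[Corollary 3.8.4]{BK}, the space $H^1_f(L_w,W')$ has dimension $\dim H^0(L_w,W')$. It contains the unramified subspace, which has the same dimension, so the two are equal. It follows that $\gamma$ maps the inertia group of $K_\infty$ at $w$ into $M_w^+\otimes\Q_2$.

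Suppose that $\gamma\neq0$. After scaling, $\gamma$ takes values in $M$ and has non-zero reduction $\overline\gamma$ modulo $2$. Let $\lambda$ be a linear form on $M/2M$ that kills $\overline M_\beta$ for all $\beta\neq\alpha$. Then $\lambda\circ\overline\gamma$ is a quadratic character of $G_{K_\infty}$ unramified outside $v_\alpha$, so it is trivial by (A3). Hence $\overline\gamma$ takes values in $\bigcap_\alpha\sum_{\beta\neq\alpha}\overline M_\beta$. This intersection is zero, since the four subspaces $\overline M_\alpha$ are independent by Lemma \ref{four}. Thus $\gamma=0$, and $c=0$ by \eqref{restriction}.

The field $L$ is totally complex, and neither $U[n]$ nor $U[n]^*(1)$ has invariants. The Euler characteristic formula \cite[II.2.2.2]{FPR} therefore reads
\begin{equation}\label{Euler}
\dim H^1_f(L,U[n])=\sum_{v\mid2}\dim H^1_f(L_v,U[n])-\tfrac12[L:\Q]\,u_n.
\end{equation}
Since $T_w^+$ is Lagrangian, $\omega$ maps to zero in $\wedge^2(T/T_w^+)$. So the weight $0$ occurs in $U[n]$ with multiplicity $\rk\Lie_n(T/T_w^+)=\ell_n$, and all other weights are positive. By purity there are no local invariants. The sum in \eqref{Euler} is thus $[L:\Q](u_n-\ell_n)$, which proves (2).

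For (3) we may take $W$ irreducible. We claim that a class in $H^1(L,W)$ which is unramified at every finite place is zero. For trivial $W$ this is the finiteness of the class group. Otherwise it follows from \eqref{restriction}, because $K_\infty$ has no unramified quadratic extension. The claim gives the case $j=1$. The case $j=2$ follows by Poitou--Tate duality from the case $j=1$ for $W^*(1)$.
\end{proof}

\subsection{Consequences for Kim's inequality}

\begin{proposition}\label{gap}
An admissible curve satisfies the conclusions of Theorem \ref{ThmB}.
\end{proposition}

\begin{proof}
By the claim at the end of the last proof, $J(L)\otimes\Q_2\subseteq H^1_f(L,V)$ injects into $\bigoplus_{v\mid2}H^1_f(L_v,V)$. This space has dimension $gd$, which gives the bound on the rank. Now sum \eqref{Euler} over the depths $2,\dots,n$.
\end{proof}

\section{The monodromy of the universal curve}\label{MonodromySection}

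This section prepares the verification of (A3). Everything in it depends only on $g$.

Let $R=\Z[i,\frac12]$. Let $\cC_j\subset\mathbb{A}^j_R$ be the open subscheme on which all differences of coordinates are invertible, and put $\cC=\cC_m$. Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(\cC)$, and let $\Pi^\geo\subseteq\Pi$ be the image of $\pi_1(\cC_{\overline\Q})$. The group $\Pi^\geo$ is a quotient of the pro-$2$ completion of the pure braid group. The curve $y^2=\prod_j(x-a_j)$ over $\cC$ gives a representation $\rho:\Pi\to G$, whose kernel we call $\cR$. A point $a\in\cC(F)$ over a field $F$ gives a homomorphism $s_a:G_F\to\Pi$, well defined up to conjugacy.

\begin{lemma}\label{cohomology}
The classes of $i$, $1+i$ and the differences of coordinates form a basis of $H^1(\cC_j,\mu_2)$. Every class in $H^2(\cC,\mu_2)$ has the form
\[
\sum_{1\leq l<j\leq m}(a_j-a_l)\cup w_{jl},\qquad w_{jl}\in H^1(\cC_{j-1},\mu_2).
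\]
\end{lemma}

\begin{proof}
The Picard and Brauer groups of $R$ vanish, so $H^1(R,\mu_2)=B$ and $H^2(R,\mu_2)=0$. The scheme $\cC_j$ is the complement of $j-1$ disjoint sections in the affine line over $\cC_{j-1}$. Homotopy invariance and the Gysin sequence give
\[
H^k(\cC_j,\mu_2)=H^k(\cC_{j-1},\mu_2)\oplus\bigoplus_{l<j}(a_j-a_l)\cup H^{k-1}(\cC_{j-1},\mu_2).
\]
Both assertions follow by induction.
\end{proof}

For $I\subseteq\{1,\dots,m\}$, let $\tau_I\in\Pi^\geo$ be the Dehn twist about a simple closed curve that encloses exactly the marked points in $I$. Any two such curves differ by a pure braid, so $\tau_I$ is well defined up to conjugacy.

\begin{lemma}\label{kernel}
We have $\rho(\Pi^\geo)=G\cap\Sp_{2g}(\Z_2)$ and $\rho(\Pi)=G$. The group $\cR\cap\Pi^\geo$ is topologically generated by the conjugates of the elements $\tau_I^2$ with $\#I\in\{3,5\}$.
\end{lemma}

\begin{proof}
The image of the pure braid group in $\Sp_{2g}(\Z)$ is the level $2$ subgroup $\Gamma(2)$ \cite{AC}. The kernel is generated by squares of Dehn twists about curves enclosing $3$ or $5$ points \cite{BMP}. By the congruence subgroup property \cite{BMS}, the profinite completion of $\Gamma(2)$ is $(G\cap\Sp_{2g}(\Z_2))\times\prod_{\ell\neq2}\Sp_{2g}(\Z_\ell)$. Each factor $\Sp_{2g}(\Z_\ell)$ is generated by pro-$\ell$ subgroups, so the pro-$2$ completion of $\Gamma(2)$ is the first factor. The statements on $\Pi^\geo$ now follow from the right exactness of pro-$2$ completion. Finally, $\nu\circ\rho$ is the cyclotomic character of $\Q(i)$, whose image is $1+4\Z_2$.
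\end{proof}

\begin{lemma}\label{inertia}
Let $K$ be a number field containing $i$, let $a\in\cC(K)$, let $\#I\geq 2$, and let $\mathfrak q$ be an odd prime at which $a$ is integral. Suppose that for $j\neq l$ the valuation $v_{\mathfrak q}(a_j-a_l)$ is $2$ when $j,l\in I$ and is $0$ otherwise. Then $s_a$ maps the inertia group at $\mathfrak q$ onto a conjugate of the closed subgroup generated by $\tau_I^2$.
\end{lemma}

\begin{proof}
Fix distinct $j_0,j_1\in I$. Use as coordinates $a_{j_0}$, $t=a_{j_1}-a_{j_0}$, the ratios $(a_j-a_{j_0})/t$ for the other $j\in I$, and the $a_j$ for $j\notin I$. Allowing $t=0$ embeds $\cC$ in a smooth $R$-scheme, as the complement of a smooth irreducible divisor $D$.

By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, a Galois cover of $\cC$ of $2$-power degree is given, \'etale locally along $D$, by extracting a root of $t$. As $D$ is connected, the inertia groups at all its points are conjugate. At a complex point the inertia group is generated by a loop around $t=0$, which is the full twist $\tau_I$. The point $a$ meets $D$ at $\mathfrak q$ with multiplicity $2$, and the lemma follows.
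\end{proof}

Let $\Phi$ be the group of $\Pi$-invariant continuous characters $\cR\to\F_2$. It sits in an exact sequence $H^1(\Pi,\F_2)\to\Phi\to H^2(G,\F_2)$, so it is finite. Hence
\[
\widehat G=\Pi\Big/\bigcap_{\psi\in\Phi}\ker\psi
\]
is an extension of $G$ by a finite group, and so is a compact $2$-adic Lie group. Fix $r$ such that every closed subgroup of $\widehat G$ is generated by $r$ elements.

Let $F/\Q_2(i)$ be finite and let $a\in\cC(F)$. Write $F_a$ for the extension cut out by $G_F\to\Pi\to\widehat G$, and define
\[
P(a)=\{u:\sqrt u\in F^{\nr}(J[2^\infty])\}\ \subseteq\ \widehat P(a)=\{u:\sqrt u\in F^{\nr}F_a\}\ \subseteq\ F^\times\otimes\F_2.
\]
Then $\dim\widehat P(a)\leq r+1$.

\begin{lemma}\label{constant}
Every non-empty open subset of $\cC(F)$ contains a non-empty open subset on which $\widehat P(a)$ is constant.
\end{lemma}

\begin{proof}
The field $F_a$ is a union of splitting fields of fibres of finite \'etale covers of $\cC$. By Krasner's lemma, each of these splitting fields is locally constant in $a$. So $\widehat P(a')\supseteq\widehat P(a)$ for $a'$ close to $a$. It remains to choose $a$ with $\widehat P(a)$ maximal.
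\end{proof}

\section{The base field}\label{FieldSection}

For a number field $L$ containing $i$, let $H_L=\bigoplus_{v\mid2}L_v^\times\otimes\F_2$. We equip it with the perfect pairing given by the sum of the Hilbert symbols. Let $E_L\subset L^\times\otimes\F_2$ consist of the classes with even valuation at every odd prime.

We call $L$ \textit{faithful} if $E_L\to H_L$ is injective. In that case $E_L$ is its own orthogonal complement in $H_L$. Indeed, it is isotropic by Hilbert reciprocity, and it contains $\cO_L[\frac12]^\times\otimes\F_2$, which has dimension $\frac12\dim H_L$.

A \textit{prime element} is an element of $L^\times$ with valuation $1$ at one odd prime and valuation $0$ at all other odd primes. By Dirichlet's theorem for ray classes, there are prime elements that approximate any given non-zero elements at the places above $2$, and any given units at finitely many odd places. The associated odd prime can be taken arbitrarily large.

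\subsection{Quadratic steps}

\begin{lemma}\label{norm}
Let $\pi_0,\dots,\pi_t$ be prime elements belonging to distinct primes, and put $L'=L(\sqrt{\pi_0\cdots\pi_t})$. The norm $N$ maps $E_{L'}$ into the subspace of $E_L$ orthogonal to all the $\pi_j$. Its kernel on $E_{L'}$ is the image of $E_L+\langle\pi_0,\dots,\pi_t\rangle$.
\end{lemma}

\begin{proof}
Let $u\in E_{L'}$. Clearly $Nu\in E_L$. Since $Nu$ is a norm, the symbol $(Nu,\pi_0\cdots\pi_t)$ is trivial at the prime of $\pi_j$, and there it equals $(Nu,\pi_j)$. The latter symbol is also trivial at all other odd places. By reciprocity, $Nu$ is orthogonal to $\pi_j$ in $H_L$.

The kernel of $N$ on $L'^\times\otimes\F_2$ is the image of $L^\times\otimes\F_2$. A class from $L$ lies in $E_{L'}$ exactly when it has even valuation at the odd primes that are unramified in $L'$. This gives the last assertion.
\end{proof}

\begin{lemma}\label{tower}
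Let $f_0$ be a power of $2$, and let $e_0\geq1$. There is a faithful field $K_1$ with a single place above $2$ such that:
\begin{itemize}
\item this place has residue degree $f_0$ and ramification index at least $e_0$;
\item $B$ injects into $E_{K_1}$, and $\delta\notin E_{K_1}$;
\item every odd prime of $K_1$ has norm at least $m$.
\end{itemize}
\end{lemma}

\begin{proof}
The field $L=\Q(i)$ has a single place above $2$, and $E_L=B$. The three non-zero classes of $B$ define extensions that ramify above $2$. So $L$ is faithful and $\delta\notin E_L$.

Given any faithful $L$ with a single place above $2$ and $\delta\notin E_L$, choose $z\in H_L$ with either $z=\delta$ or $z\notin E_L+\langle\delta\rangle$. The second choice is possible because $E_L$ has codimension at least $2$. Let $\pi$ be a prime element of class $z$ that is a non-residue at each odd prime of norm less than $m$. Put $L'=L(\sqrt\pi)$. The place above $2$ is inert in the first case and ramified in the second. Moreover, $E_L$ injects into $E_{L'}$.

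If $u\in E_{L'}$ is locally trivial, then so is $Nu$, and hence $Nu=0$. By Lemma \ref{norm}, $u$ comes from an element of $E_L\cap\langle z\rangle=0$. So $L'$ is faithful.

Suppose that $u\in E_{L'}$ is locally the unramified class. In the inert case $Nu=\delta$, which is impossible. In the ramified case $Nu=0$, so $u$ comes from an element of $E_L\cap(\delta+\langle z\rangle)$, and this set is empty. So the construction can be repeated with $L'$.

Take $\log_2f_0$ inert steps, followed by sufficiently many ramified steps. Each step squares the norms of the odd primes of norm less than $m$.
\end{proof}

\begin{lemma}\label{split}
Let $L$ be faithful, and let $E_0\subseteq E_L$ be a subspace. There is a faithful quadratic extension $L'/L$, split at all places above $2$, with the following properties. Write $H_{L'}=H_L\oplus H_L$. Then every $(x,y)\in E_{L'}$ satisfies $x+y\in E_0$, and $(x,x)\in E_{L'}$ if and only if $x\in E_0^\perp$.
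\end{lemma}

\begin{proof}
Choose prime elements $\pi_1,\dots,\pi_t$ whose classes form a basis of $E_0^\perp/E_L$. Choose another one, $\pi_0$, such that $\pi_0\cdots\pi_t$ is trivial in $H_L$. We take them to belong to distinct primes. The map $E_L+\langle\pi_0,\dots,\pi_t\rangle\to H_L$ has image $E_0^\perp$ and kernel $\langle\pi_0\cdots\pi_t\rangle$.

Let $L'$ be as in Lemma \ref{norm}. Then $N(E_{L'})\subseteq E_0$, and the kernel of $N$ on $E_{L'}$ maps isomorphically onto the diagonal copy of $E_0^\perp$. A locally trivial element of $E_{L'}$ lies in this kernel, so $L'$ is faithful.
\end{proof}

\subsection{Four ordinary curves}

Fix $f_0$, a power of $2$, such that the field $k$ with $2^{f_0}$ elements has at least $4g+6$ elements. Let $K_1$ be given by Lemma \ref{tower}, with $e_0$ large. Let $F$ be its completion above $2$, and put
\[
H=F^\times\otimes\F_2,\qquad h=\dim H,\qquad C=\langle i,\delta\rangle\subset H.
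\]
Then $\dim C=2$ and $h>e_0$. All the lower bounds that we impose on $e_0$ and $h$ depend only on $g$.

\begin{proposition}\label{local}
If $e_0$ is large enough, there are non-empty open sets $\Omega_\alpha\subset\cC(F)\cap\cO_F^m$, for $0\leq \alpha\leq 3$, with the following properties.
\begin{itemize}
\item[(1)] For $a\in\Omega_\alpha$ the curve has good ordinary reduction, and the kernel of reduction on $J[2]$ is $\Lambda_\alpha$.
\item[(2)] The spaces $P(a)=P_\alpha$ and $\widehat P(a)=\widehat P_\alpha$, and the valuations of the $a_j-a_l$, are constant on $\Omega_\alpha$.
\item[(3)] $P_\alpha\cap P_\beta=C$ for $\alpha\neq\beta$.
\end{itemize}
\end{proposition}

\begin{proof}
We first choose $4g+6$ polynomials $\beta_j\in k[x]$ with distinct constant terms, such that no non-empty product of distinct differences $\beta_j-\beta_l$ ($l<j$) is a square. Given $\beta_1,\dots,\beta_{j-1}$, take distinct monic irreducible polynomials $p_1,\dots,p_{j-1}$ that are different from $x$ and divide no earlier difference. Then choose $\beta_j$ with a new constant term and with $\beta_j\equiv\beta_l+p_l\pmod{p_l^2}$ for all $l<j$. The polynomial $p_l$ divides $\beta_j-\beta_l$ exactly once, and divides no other difference constructed so far, as required.

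Each of these products contains a monomial of odd degree. We have $\cO_F/2\simeq k[x]/(x^e)$ with $e\geq e_0$, and squares in this ring contain only monomials of even degree. So for large $e_0$, lifts of the $\beta_j$ to $\cO_F$ have unit differences that are independent in $H$. After discarding two of the lifts, we may assume that the remaining differences are independent modulo $C$. Divide the remaining $4(g+1)$ lifts into four groups of equal size, one for each $\alpha$.

Let $b_0,\dots,b_g$ be the group for $\alpha$, and put $c_j=b_j-b_0$. Define a point $a$ by
\[
a_\alpha=-1,\qquad a_{\alpha+j}=4b_j,\qquad a_{\alpha-j}=4b_j+16c_j\qquad(1\leq j\leq g).
\]
With $x=4t$ and $y=4^gY$, the curve becomes
\[
Y^2=(1+4t)\prod_{j=1}^g(t-b_j)(t-b_j-4c_j)=q(t)^2+4q_1(t).
\]
Here $q=\prod_{j=1}^g(t-b_j)$, and $q_1\equiv q^2\big(t+\sum_jc_j/(t-b_j)\big)$ modulo $2$. The substitution $Y=q+2z$ gives the integral model $z^2+qz=q_1$. Its special fibre is integral, has arithmetic genus $g$, and is birational to
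\[
w^2+w=t+\sum_{j=1}^g\frac{\overline c_j}{t-\overline b_j}.
\]
The right-hand side has $g+1$ simple poles. So this Artin--Schreier curve has genus $g$, and it has $2$-rank $g$ by the Deuring--Shafarevich formula. The reduction is therefore good and ordinary.

There is only one point above each pole. Hence the Weierstrass points with indices $\alpha\pm j$ have the same reduction. The kernel of reduction on $J[2]$ thus contains $\Lambda_\alpha$, and equals it because both have order $2^g$. The same calculation applies to all points close to $a$, which proves (1).

For these points, the inertia group acts on $T$ through an extension of a closed subgroup of $1+4\Z_2$ by a closed subgroup of $\mathrm{Sym}^2\Z_2^g$. This gives $\dim P(a)\leq2+\binom{g+1}2$. On the other hand, $P(a)$ contains $C$. It also contains every $a_j-a_l$, because the $2$-descent map $x-a_l$ sends $e_j$ to $a_j-a_l$, and $e_j$ is divisible by $2$ over $F(J[4])$. Comparing dimensions, we find
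\[
P(a)=C\oplus\langle b_j-b_l:\ 0\leq l<j\leq g\rangle.
\]
This proves (3). Property (2) holds after shrinking the neighbourhood, by Lemma \ref{constant}.
\end{proof}

\subsection{Splitting the place above $2$}

\begin{proposition}\label{field}
If $h$ is large enough, there is a faithful extension $K/K_1$ of degree $4$, with four places $v_0,\dots,v_3$ above $2$, that has the following property. If $u\in E_K$ lies in $P_\beta$ at $v_\beta$ for three values of $\beta$, then $u\in\langle i\rangle$.
\end{proposition}

\begin{proof}
Put $P=\sum_\alpha P_\alpha$. Its dimension is bounded in terms of $g$, and we assume $h>6\dim P+2$. Since $\delta\notin E_{K_1}=E_{K_1}^\perp$, half of the elements of $E_{K_1}$ pair non-trivially with $\delta$. Choose such an element $\epsilon$ outside $P$. Apply Lemma \ref{split} to $\langle\epsilon\rangle$, and call the resulting field $K_2$.

Let $Y=P\oplus P$ and $Y'=(P+\langle\epsilon\rangle)^{\oplus2}$, regarded as subspaces of $H_{K_2}=H^2$. As $E_{K_2}$ is its own orthogonal complement, the map $E_{K_2}\to(Y/(Y\cap E_{K_2}))^*$ is surjective. Its kernel has dimension at least $h-2\dim P$. We may therefore lift a basis of the target, one vector at a time, to vectors that are independent modulo $Y'$. Their span $E_0$ satisfies
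\begin{equation}\label{E0}
E_0\cap Y'=0,\qquad E_0^\perp\cap Y=E_{K_2}\cap Y.
\end{equation}
Apply Lemma \ref{split} to $E_0$ to obtain $K$. Label its places so that $v_0,v_1$ lie above the first $2$-adic place of $K_2$, and $v_2,v_3$ above the second.

Let $u=(x_0,x_1,x_2,x_3)\in E_K$. By symmetry, we may suppose that $x_\beta\in P_\beta$ for $\beta=0,1,2$. The norm $(x_0+x_1,x_2+x_3)$ lies in $E_0$. Its first entry is in $P$, and the sum of its entries is in $\langle\epsilon\rangle$. So it lies in $Y'$, and it vanishes by \eqref{E0}.

It follows that $x_0=x_1\in P_0\cap P_1=C$, that $x_2=x_3$, and that $(x_0,x_2)\in E_0^\perp\cap Y\subseteq E_{K_2}$. Then $x_0+x_2\in\langle\epsilon\rangle\cap P=0$. Hence all four entries are equal, and they lie in $C\cap\epsilon^\perp=\langle i\rangle$. Since $K$ is faithful, $u\in\langle i\rangle$.
\end{proof}

\section{A dense set of admissible curves}\label{CurveSection}

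We keep the field $K$ of Proposition \ref{field}, and identify each $K_{v_\alpha}$ with $F$.

\subsection{Auxiliary primes}

We shall impose one congruence condition on $a\in\cO_K^m$ at each of finitely many distinct odd primes $\mathfrak q_1,\dots,\mathfrak q_s$. There are two types of condition.
\begin{itemize}
\item[(I)] For each pair $l<j$ and each non-zero $w\in H^1(\cC_{j-1},\mu_2)$ there is one prime. At this prime, $a_j-a_l$ has valuation $1$, all other differences are units, and $w(a)$ is a non-residue.
\item[(II)] For each $I$ with $\#I\in\{3,5\}$ there is one prime, at which the hypothesis of Lemma \ref{inertia} holds.
\end{itemize}
The number $s$ depends only on $g$. A condition of type (II) can be met at every large prime. So can a condition of type (I) with $w\notin B$, by the Lang--Weil estimate. For $w\in B$, it can be met at every large prime at which $w$ is a non-residue.

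For each pair $l<j$, we single out one of the conditions of type (I) for that pair, and call it \textit{distinguished}.

\begin{lemma}\label{auxiliary}
If $h\geq3(r+1)+s+9$, there are prime elements $\pi_1,\dots,\pi_s\in\cO_K$, belonging to distinct primes $\mathfrak q_1,\dots,\mathfrak q_s$, such that the following hold.
\begin{itemize}
\item[(1)] The $k$-th condition can be met at $\mathfrak q_k$.
\item[(2)] If the $k$-th condition is distinguished for $l<j$, then the valuation of $\pi_k$ at each $v_\alpha$ is that of $a_j-a_l$ on $\Omega_\alpha$. Otherwise $\pi_k$ is a unit above $2$.
\item[(3)] If $u\in E_K+\langle\pi_1,\dots,\pi_s\rangle$ lies in $\widehat P_\beta$ at $v_\beta$ for three values of $\beta$, then $u\in E_K$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose the classes $z_k\in H_K=H^4$ of the $\pi_k$ in turn. By reciprocity, the quadratic character of $b\in B$ at $\mathfrak q_k$ is the pairing of $b$ with $z_k$. The parity of the valuation at $v_\alpha$ is the pairing with $\delta$ placed at $v_\alpha$. The six classes involved are independent, because $B$ injects into $H$ and does not contain $\delta$. So there is an affine subspace of codimension $6$ in which every class is represented by prime elements satisfying (1) and (2).

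Let $Z_\alpha\subset H^4$ be the sum of $E_K$, the whole $\alpha$-th factor, and the subspaces $\widehat P_\beta$ of the other three factors. As $\dim E_K=2h$, it has codimension at least $h-3(r+1)$. The four subspaces $Z_\alpha+\langle z_1,\dots,z_{k-1}\rangle$ thus have codimension at least $9$, and cannot cover the affine subspace. Choose $z_k$ outside all four. Then $z_1,\dots,z_s$ are independent modulo each $Z_\alpha$, which gives (3).
\end{proof}

Let $S_0$ consist of the $v_\alpha$ and the $\mathfrak q_k$. Let $\mathcal A$ be the set of $a\in\cO_K^m$ such that:
\begin{itemize}
\item $a\in\Omega_\alpha$ at $v_\alpha$, for each $\alpha$;
\item $a$ satisfies the conditions (I) and (II);
\item the part of each ideal $(a_j-a_l)$ supported outside $S_0$ is a prime ideal $\mathfrak p_{jl}$.
\end{itemize}

We use the following consequence of Kai's asymptotic formula.

\begin{theorem}[\cite{Kai}]\label{KaiThm}
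Let $\psi_1,\dots,\psi_t:\Z^D\to\cO_K$ be affine-linear maps, with $t\geq2$. Suppose that for $j\neq l$, the linear part of $\psi_j$ has finite cokernel when restricted to the kernel of the linear part of $\psi_l$. Suppose also that for each rational prime $\ell$, there is an $x$ with all the $\psi_j(x)$ prime to $\ell$. Then, as $Y\to\infty$, there are $\gg Y^D/(\log Y)^t$ points $x\in\Z^D\cap[-Y,Y]^D$ for which every $\psi_j(x)$ generates a prime ideal.
\end{theorem}

\begin{lemma}\label{dense}
The set $\mathcal A$ is Zariski dense in $\mathbb{A}^m_K$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the local conditions at $S_0$ hold on a coset $a^0+Q\cO_K^m$, where $Q$ is a large power of $2\pi_1\cdots\pi_s$. Put
\[
\kappa_{jl}=\prod_k\pi_k^{v_{\mathfrak q_k}(a^0_j-a^0_l)},\qquad
\psi_{jl}(x)=\frac{a_j^0-a_l^0+Q(x_j-x_l)}{\kappa_{jl}}\qquad(x\in\cO_K^m,\ l<j).
\]
By Lemma \ref{auxiliary}(2), the $\psi_{jl}$ take values in $\cO_K$, and these values are units at $S_0$. Their linear parts are pairwise non-proportional $K$-linear forms. Every prime outside $S_0$ has norm at least $m$, so modulo such a prime the coordinates of $a^0+Qx$ can be made distinct. Thus Theorem \ref{KaiThm} applies with $D=m[K:\Q]$. A hypersurface contains only $O(Y^{D-1})$ points of the box, so it cannot contain $\mathcal A$.
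\end{proof}

\subsection{Admissibility}

The next theorem completes the proofs of Theorems \ref{ThmA} and \ref{ThmB}.

\begin{theorem}\label{existence}
For every $a$ in the Zariski dense set $\mathcal A$, the curve $y^2=\prod_j(x-a_j)$ is admissible.
\end{theorem}

\begin{proof}
Condition (A2) holds by Proposition \ref{local}.

\textit{Step 1: specialisation at $a$ is injective on $H^1(\cC,\mu_2)$ and $H^2(\cC,\mu_2)$.} We use Lemma \ref{cohomology}. In degree $1$, the primes of type (I) show that the $a_j-a_l$ are independent modulo $B$, and $B$ injects into $K^\times\otimes\F_2$.

In degree $2$, take a non-zero class $\sum(a_j-a_l)\cup w_{jl}$. Choose $w_{jl}\neq0$ with $j$ maximal, and let $\mathfrak q$ be the prime of type (I) attached to $(l,j,w_{jl})$. The non-zero coefficients $w_{j'l'}$ involve only the first $j-1$ coordinates, so they specialise to units at $\mathfrak q$. Hence the only term with a non-trivial Hilbert symbol at $\mathfrak q$ is $(a_j-a_l)\cup w_{jl}(a)$. The specialised class is therefore non-zero.

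Injectivity in degree $1$ implies that $s_a:G_K\to\Pi$ is surjective. Lemma \ref{kernel} now gives (A1).

\textit{Step 2: a quadratic extension of $K_\infty$ comes from $\cC$, up to a twist.} Suppose that (A3) fails for $\alpha$. The quadratic characters of $G_{K_\infty}$ unramified outside $v_\alpha$ then form a non-zero discrete $\F_2$-module for the pro-$2$ group $G$. So there is such a character $\phi\neq0$ that is invariant under $G$. We shall show that $\phi=0$.

The group $\widetilde G=G_K/\ker\phi$ is a central extension of $G$ by $\F_2$, and its class becomes trivial in $H^2(K,\F_2)$. The group $H^2(\pi_1(\cC),\F_2)$ injects into $H^2(\cC,\mu_2)$, and hence into $H^2(K,\F_2)$ by Step 1. So $\rho$ lifts to a homomorphism $\rho':\Pi\to\widetilde G$.

The projection $G_K\to\widetilde G$ and $\rho'\circ s_a$ are two lifts of $\rho\circ s_a$. They therefore differ by a character $\chi_u$, with $u\in K^\times\otimes\F_2$. Both lifts are unramified outside $S_0$ and the primes $\mathfrak p_{jl}$. We may twist $\rho'$ by the Kummer characters of the units $a_j-a_l$ on $\cC$, and in this way arrange that $u$ has even valuation at every $\mathfrak p_{jl}$. Then $u\in E_K+\langle\pi_1,\dots,\pi_s\rangle$. Putting $\psi=\rho'|_{\cR}\in\Phi$, we have
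\begin{equation}\label{phi}
\phi=\psi\circ s_a+\chi_u\qquad\text{on }G_{K_\infty}.
\end{equation}

\textit{Step 3: $u$ lies in $E_K$.} Let $\beta\neq\alpha$, and work at $v_\beta$. Both $\phi$ and $\psi\circ s_a$ vanish on the absolute Galois group of $F^{\nr}F_a$. By \eqref{phi}, so does $\chi_u$. This says that $u\in\widehat P_\beta$ at $v_\beta$. Lemma \ref{auxiliary}(3) gives $u\in E_K$.

\textit{Step 4: $\psi$ comes from $B$.} At a prime of type (II), Lemmas \ref{kernel} and \ref{inertia} show that the inertia group lies in $G_{K_\infty}$. Both $\phi$ and $\chi_u$ vanish on it, the latter by Step 3. Hence $\psi(\tau_I^2)=0$ whenever $\#I\in\{3,5\}$. By Lemma \ref{kernel}, $\psi$ factors through
\[
\cR/(\cR\cap\Pi^\geo)\simeq\ker\big(\nu\circ\rho:\Pi/\Pi^\geo\to1+4\Z_2\big).
\]
Since $H^2(1+4\Z_2,\F_2)=0$, this invariant character extends to $\Pi/\Pi^\geo$. By Lemma \ref{cohomology}, the quadratic characters of $\Pi/\Pi^\geo$ are the $\chi_b$ with $b\in B$. So \eqref{phi} becomes $\phi=\chi_{u'}|_{G_{K_\infty}}$ for some $u'\in E_K$.

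\textit{Step 5: conclusion.} For $\beta\neq\alpha$, the character $\phi$ is unramified above $v_\beta$. This means that $u'\in P_\beta$ at $v_\beta$. By Proposition \ref{field}, $u'\in\langle i\rangle$. But $K_\infty$ contains $\sqrt i$, so $\phi=0$. This contradiction proves (A3).
\end{proof}

\end{document}
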